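\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{note}[theorem]{Note}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Sp}{\mathbf{S}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\widehat{d}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Total curvature and the spherical isoperimetric inequality]
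{Total curvature and the spherical isoperimetric inequality in manifolds with curvature at most one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the isoperimetric inequality of the unit sphere holds in every complete Riemannian manifold with sectional curvature at most $1$ and injectivity radius at least $\pi$, and also in convex balls with curvature at most $1$. This is the counterpart, for a positive curvature bound, of the generalized Cartan-Hadamard conjecture. It follows from a sharp lower bound for a total curvature of submanifolds.
\end{abstract}

\subjclass[2020]{Primary: 53C20, 49Q20; Secondary: 53C42, 58J05.}
\keywords{Isoperimetric profile, CAT(1) manifold, mean curvature, Sobolev inequality, center of mass.}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $M$ be a complete connected Riemannian manifold of dimension $n\geq 3$. A \emph{CAT(1) domain} $X\subset M$ is either $M$ itself, or a compact domain with smooth boundary of positive definite second fundamental form, such that
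\begin{enumerate}[(i)]
\item the sectional curvature of $M$ is at most $1$ on $X$;
\item any two points of $X$ are joined by a minimizing geodesic of $M$ which lies in $X$;
\item if two points of $X$ are at distance less than $\pi$, then neither is in the cut locus of the other.
\end{enumerate}
There are two basic examples, both in manifolds with curvature at most $1$. One is $X=M$, when $\textup{inj}(M)\geq\pi$. The other is a closed ball of radius less than $\frac12\min\{\pi,\textup{inj}(M)\}$ \cite[Ch. 5]{cheeger-ebin}.

The model for these spaces is the unit sphere $\Sp^n$. Put $\omega_n:=\vol(\Sp^n)$. For $0\leq t\leq\omega_n/2$, let $\I(t)$ be the perimeter of a ball of volume $t$ in $\Sp^n$, and for $t\geq\omega_n/2$ set $\I(t):=\omega_{n-1}$. The isoperimetric inequality in the sphere says that sets $\Omega\subset\Sp^n$ with $\vol(\Omega)\leq\omega_n/2$ satisfy
\be\label{eq:II}
\per(\Omega)\geq \I\big(\vol(\Omega)\big).
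\ee

\begin{problem}\label{prob:1}
Does \eqref{eq:II} hold for sets of volume at most $\omega_n/2$ in every CAT(1) domain?
\end{problem}

When the curvature bound is a constant $k\leq 0$, and $M$ is simply connected, the corresponding assertion is the generalized Cartan-Hadamard conjecture. After the work of Weil \cite{weil} and Bol \cite{bol} on surfaces, Kleiner \cite{kleiner} proved it for $n=3$, and Croke \cite{croke} for $n=4$ and $k=0$. In 2026 Chen, Ghomi and Wang \cite{cgw5,cgw} reached $n\leq 9$ for $k=0$, and proofs in all dimensions were given by OpenAI \cite{openai1,openai2}; see also Agnoletto, Da Silva, Nardulli and Resende \cite{adnr}.

Less is known for a positive bound. Bol's inequality covers disks in surfaces. Hoffman and Spruck \cite{hoffman-spruck} obtained inequalities with nonsharp constants in all dimensions. Morgan and Johnson \cite{morgan-johnson} and Druet \cite{druet} proved sharp comparisons for volumes below a threshold which depends on the manifold. The closest result is due to Kloeckner and Kuperberg \cite{kloeckner-kuperberg}, who established \eqref{eq:II} in dimensions $2$ and $4$ for regions with unique geodesics. As far as we know, Problem \ref{prob:1} has remained open in the other dimensions, even for convex balls. We answer it as follows.

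\begin{theorem}\label{thm:main}
Let $X\subset M^n$ be a CAT(1) domain, $n\geq3$, and $\Omega\subset X$ be a measurable set of finite volume. If $X=M$ is compact, assume that $\vol(\Omega)\leq\vol(M)/2$. Then \eqref{eq:II} holds. When $0<\vol(\Omega)<\omega_n/2$, equality holds only if $\Omega$ is, up to a null set, a geodesic ball isometric to a ball in $\Sp^n$.
\end{theorem}

Here $\per$ is the full perimeter in $M$, including any part on $\partial X$. If $X=M$, then $\vol(M)\geq\omega_n$ by G\"unther's volume comparison, so all volumes in Problem \ref{prob:1} are covered. Rescaling gives the theorem for any bound $k>0$.

Our plan comes from the paper of Ghomi and Spruck \cite{ghomi-spruck}, which extends Kleiner's approach to all dimensions. They divide the isoperimetric problem into two parts. The first is a sharp lower bound for the total curvature of a hypersurface. To obtain it they propose to integrate a divergence identity across level sets, and so compare the hypersurface with a small sphere, where the constant $\omega_{n-1}$ appears. The second part converts the curvature bound into the isoperimetric inequality, by applying it to the convex hull of a perimeter minimizer trapped in a ball.

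In our setting large balls are not convex, and the convex hull of a minimizer may be all of $M$. So we need a curvature bound which applies to the minimizer itself. We will show that closed submanifolds $\Sigma^m\subset X$, $m\geq 2$, satisfy
\be\label{eq:total}
\int_\Sigma (1+h^2)^{m/2}\geq\omega_m,
\ee
where $h$ is the length of the mean curvature vector, normalized as the average of the principal curvatures. For $m\geq3$ this follows from a Sobolev inequality in which both constants are those of the sphere:

\begin{theorem}\label{thm:sobolev}
Let $\Sigma^m$, $3\leq m\leq n$, be a smooth submanifold without boundary of a CAT(1) domain. Then every compactly supported $\C^1$ function $f$ on $\Sigma$ satisfies
\be\label{eq:sobolev}
\int_\Sigma\left(\frac{4}{m(m-2)}|\nabla f|^2+(1+h^2)f^2\right)\geq\omega_m^{2/m}\left(\int_\Sigma|f|^{\frac{2m}{m-2}}\right)^{\frac{m-2}{m}}.
\ee
\end{theorem}

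The method for proving \eqref{eq:sobolev} is not ours. One takes an extremal function for a hypothetical counterexample, weights the chords of $\Sigma$ by that function, and estimates their mean square from both sides. To the best of our knowledge this is due to \cite{openai1,openai2}, in nonpositive curvature, and Sections \ref{sec:comparison} and \ref{sec:total} should be read as an adaptation of it. The differential inequality in Proposition \ref{prop:upper} is in the spirit of Bakry and Ledoux \cite{bakry-ledoux}, and the case $m=2$ of \eqref{eq:total} is a version of the Li-Yau inequality \cite{li-yau}. No result of \cite{openai1,openai2} is used below.

A positive curvature bound adds two difficulties. First, $\Sigma$ may have chords longer than $\pi$ and need not have a useful center of mass. This is handled in Section \ref{sec:distance} by truncating the distance function. The comparison inequality is then derived in Section \ref{sec:comparison}, and is applied in Section \ref{sec:total} to prove \eqref{eq:total} and \eqref{eq:sobolev}. Second, when $M$ is not compact there may be no convex balls in which to trap a minimizer. In Section \ref{sec:iso} we replace the trapping by Ekeland's variational principle, and prove Theorem \ref{thm:main}.

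Theorem \ref{thm:main} applies to many compact manifolds of positive curvature. By Klingenberg's estimates \cite[Ch. 5]{cheeger-ebin}, $\textup{inj}(M)\geq\pi$ if $M$ is compact and simply connected, and its curvature $K$ satisfies $1/4<K\leq1$, or $0<K\leq1$ with $n$ even. Through symmetrization \cite[Ch. IV]{chavel}, the theorem also yields the spherical Faber-Krahn inequality for bounded domains of volume at most $\omega_n/2$ in $X$.

\section{The Truncated Distance Function}\label{sec:distance}

From now on $X\subset M$ is a CAT(1) domain, $g=\langle\cdot,\cdot\rangle$ is the metric of $M$, and $d$ is its distance function. We set
$$
\dd:=\min\{d,\pi\},\qquad d_o:=d(o,\cdot),\qquad \dd_o:=\dd(o,\cdot).
$$
Gradients and Hessians in $M$ are written $\ol\nabla$ and $\ol\nabla^2$. Let $o,x\in X$ with $0<d(o,x)<\pi$. The minimizing geodesic from $o$ to $x$ is unique and lies in $X$, and $d_o$ is smooth near $x$. By Hessian comparison,
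\be\label{eq:hess-d}
\ol\nabla^2d_o\geq\cot(d_o)\quad\text{on the orthogonal complement of }\ol\nabla d_o
\ee
at $x$. Consequently
\be\label{eq:hess}
\ol\nabla^2(-\cos d_o)\geq\cos(d_o)\,g\qquad\text{on }X\cap\{d_o<\pi\}.
\ee
Let $e_o(x)\in T_oM$ be the unit initial velocity of this geodesic multiplied by $\sin d(o,x)$. If $x=o$ or $d(o,x)\geq\pi$, put $e_o(x):=0$. In every case $\cos\dd_x$ is differentiable at $o$, with gradient $e_o(x)$. The law of cosines holds as an inequality with no restriction on the size of the triangle:

\begin{lemma}\label{lem:cosine}
For all $o,x,y\in X$,
$$
\cos\dd(x,y)\leq\cos\dd_o(x)\cos\dd_o(y)+\langle e_o(x),e_o(y)\rangle.
$$
\end{lemma}
\begin{proof}
The map $\Phi:=(\cos\dd_o,e_o)$ sends $X$ continuously into the unit sphere of $\R\times T_oM$. Where $d_o<\pi$, it is $\exp_o^{-1}$ followed by the exponential map of the sphere, so $|d\Phi|\leq1$ by Rauch's theorem. Elsewhere $\Phi=(-1,0)$. Thus $\Phi$ is $1$-Lipschitz along a minimizing geodesic from $x$ to $y$ in $X$. So the spherical distance between $\Phi(x)$ and $\Phi(y)$ is at most $\dd(x,y)$. Taking cosines gives the lemma.
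\end{proof}

Let $\mu$ be a Borel probability measure on $X$ without atoms, and $z\geq0$ be a bounded Borel function with $\int z\,d\mu>0$. We define the \emph{weighted chord functions}
\be\label{eq:q}
q_y(x):=z(y)z(x)\big(1-\cos\dd(x,y)\big).
\ee
The next lemma bounds their mean from below. The case $b=0$ in it accounts for measures which are too spread out to have a center.

\begin{lemma}\label{lem:center}
Set $a:=\int z\,d\mu$. There exist $o\in X$ and $b\in[0,a)$ such that $u:=z\,(a-b\cos\dd_o)$ satisfies
$$
\int u\,d\mu=a^2-b^2\leq\iint q_y(x)\,d\mu(x)\,d\mu(y).
$$
\end{lemma}
\begin{proof}
Let $G(y):=\int z\cos\dd_y\,d\mu$. The double integral equals $a^2-\int zG\,d\mu$. If $G\leq0$ on $X$, we may take $b=0$ and any $o$.

Otherwise $G$ has a positive maximum $b$ on $X$, at some point $o$, because $G\to-a$ at infinity when $X$ is not compact. Since $\mu$ has no atoms, $b<a$. By dominated convergence,
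$$
\ol\nabla G(o)=\int z\,e_o\,d\mu.
$$
If $o$ is an interior point of $X$, this vector vanishes. If $o\in\partial X$, it is a nonnegative multiple of the outward normal $\nu$. But $\langle e_o(x),\nu\rangle\leq0$ for all $x\in X$, so it vanishes in this case too. Multiplying the inequality of Lemma \ref{lem:cosine} by $z(x)$ and integrating in $x$, we obtain $G\leq b\cos\dd_o$ on $X$. Hence $\int zG\,d\mu\leq bG(o)=b^2$. Finally $\int u\,d\mu=a^2-bG(o)=a^2-b^2$.
\end{proof}

\section{The Comparison Inequality}\label{sec:comparison}

In this section $\Sigma\subset X$ is an embedded $\C^1$ submanifold without boundary, of dimension $m\geq2$ and finite volume. It need not be closed. Integrals with no indicated measure are taken over $\Sigma$ with respect to its volume. The parts of $\ol\nabla$ tangent and normal to $\Sigma$ are denoted by $\nabla$ and $\nabla^\perp$, and $H^1_0(\Sigma)$ is the closure of the compactly supported $\C^1$ functions in the $H^1$ norm.

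Let $h\geq0$ be a bounded Borel function on $\Sigma$. We say that the \emph{mean curvature of $\Sigma$ is bounded by $h$} if
\be\label{eq:first-var}
\left|\int\dv_\Sigma Y\right|\leq m\int h\,|Y^\perp|
\ee
for all compactly supported $\C^1$ sections $Y$ of $TM$ along $\Sigma$. For smooth $\Sigma$ this holds with the function $h$ of the introduction. We assume \eqref{eq:first-var}, and set
$$
Q:=1+h^2,\qquad\beta:=\frac{m-2}{2}.
$$
For $o\in X$ and constants $a\geq b\geq0$ we write
\be\label{eq:rho}
\rho:=a-b\cos\dd_o,\qquad\delta:=a^2-b^2.
\ee

\begin{lemma}\label{lem:super}
If $a>b$, then for every nonnegative $f\in H^1_0(\Sigma)$,
$$
\int\left(Q\rho^{-\beta}f-\frac2m\,\rho^{-\beta-1}\langle\nabla\rho,\nabla f\rangle\right)\geq\int\Big(\delta+\big(|\nabla^\perp\rho|-h\rho\big)^2\Big)\rho^{-\beta-2}f.
$$
\end{lemma}
\begin{proof}
First let $f\geq0$ be $\C^1$ with compact support. Choose a smooth function $0\leq\zeta\leq1$ which equals $1$ on $[0,\pi-2\e]$, vanishes on $[\pi-\e,\infty)$, and has $|\zeta'|\leq2/\e$. Apply \eqref{eq:first-var} to $Y=f\zeta(d_o)\ol\nabla\rho$. By \eqref{eq:hess},
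$$
\dv_\Sigma Y\geq\zeta\langle\nabla\rho,\nabla f\rangle+mbf\zeta\cos d_o+bf\zeta'\sin(d_o)|\nabla d_o|^2 .
$$
The last term is bounded by $4bf$, and tends to $0$ pointwise as $\e\to0$. Also $\zeta\cos d_o$ tends to $\cos d_o$ where $d_o<\pi$, and to $0\geq\cos\dd_o$ elsewhere. Since $b\cos\dd_o=a-\rho$, we obtain
\be\label{eq:weak}
-\int\langle\nabla\rho,\nabla f\rangle\geq m\int f\big(a-\rho-h|\nabla^\perp\rho|\big).
\ee
By density this holds for all nonnegative $f\in H^1_0(\Sigma)$.

Now $|\nabla\rho|^2+|\nabla^\perp\rho|^2=b^2\sin^2\dd_o=2a\rho-\rho^2-\delta$. Therefore
$$
2\rho\big(a-\rho-h|\nabla^\perp\rho|\big)=|\nabla\rho|^2+\delta-Q\rho^2+\big(|\nabla^\perp\rho|-h\rho\big)^2.
$$
Replace $f$ by $\rho^{-\beta-1}f$ in \eqref{eq:weak} and multiply by $2/m$. The terms containing $|\nabla\rho|^2$ cancel, because $\beta+1=m/2$, and the lemma follows.
\end{proof}

For the rest of this section let $m\geq3$, and set
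$$
p:=\frac{2m}{m-2},\qquad c:=\frac{4}{m(m-2)},\qquad\E(f):=\int\big(c|\nabla f|^2+Qf^2\big).
$$
Note that $c\beta=2/m$ and $p\beta=m$. We call a function $v\in H^1_0(\Sigma)$ \emph{extremal} if it is bounded, continuous and nonnegative, $V:=\int v^p>0$, and
\be\label{eq:extremal}
\E(v)=V,\qquad\E(f)\geq V^{2/m}\|f\|_p^2\quad\text{for all }f\in H^1_0(\Sigma).
\ee
Equality holds in the second condition when $f=v$. Hence
\be\label{eq:EL}
\int\big(c\langle\nabla v,\nabla f\rangle+Qvf\big)=\int v^{p-1}f\qquad\text{for all }f\in H^1_0(\Sigma).
\ee
Given such a function, put $z:=v^{1/\beta}$, so that $z^m=v^p$. Let $\mu$ be the probability measure with density $z^m/V$ on $\Sigma$, and set
$$
\D(\phi):=\frac1V\int_{\{v>0\}}v^2|\nabla\phi|^2.
$$
We say that $\phi$ is \emph{admissible} if $\phi=\Psi(z,\rho)$, where $\Psi$ is smooth on $[0,\infty)^2$ and $\rho$ is as in \eqref{eq:rho}. The function $(s,t)\mapsto s\Psi(s^{1/\beta},t)$ is $\C^1$ and vanishes for $s=0$. So $v\phi$ and $v\phi^2$ lie in $H^1_0(\Sigma)$. Also $\D(\phi)<\infty$, since $v\nabla z=z\nabla v/\beta$ where $v>0$.

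\begin{lemma}\label{lem:poincare}
Every admissible function $\phi$ satisfies
\begin{align}
\left(\int|\phi|^p\,d\mu\right)^{2/p}&\leq\int\phi^2\,d\mu+c\,\D(\phi),\label{eq:S}\\
\int\phi^2\,d\mu&\leq\left(\int\phi\,d\mu\right)^2+\frac1m\D(\phi).\label{eq:P}
\end{align}
\end{lemma}
\begin{proof}
We have $|\nabla(v\phi)|^2=v^2|\nabla\phi|^2+\langle\nabla v,\nabla(v\phi^2)\rangle$. So \eqref{eq:EL}, with $f=v\phi^2$, gives
$$
\E(v\phi)=V\left(c\,\D(\phi)+\int\phi^2\,d\mu\right).
$$
Since $2/m+2/p=1$, \eqref{eq:S} follows from \eqref{eq:extremal}. Next apply \eqref{eq:S} to $1+t\phi$ and expand at $t=0$. The terms of order $t^2$ give \eqref{eq:P}, because $c/(p-2)=1/m$.
\end{proof}

We now come to the main estimate of this section. It controls the gradient of $z\rho$ across its level sets by the distribution of its values. Neither the curvature of $M$ nor that of $\Sigma$ appears in it.

\begin{proposition}[Comparison Inequality]\label{prop:comparison}
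Let $a\geq b\geq0$, $u:=z\rho$, and $\chi\geq0$ be a smooth function on $[0,\infty)$. Then
$$
\frac{2}{mV}\int_{\{v>0\}}\big((\beta+2)\chi(u)+u\chi'(u)\big)v^2|\nabla u|^2+\delta\int\chi(u)\,d\mu\leq\int u^2\chi(u)\,d\mu.
$$
\end{proposition}
\begin{proof}
We may assume that $a>b$, since the case $a=b$ then follows by letting $a$ decrease to $b$. Set $w:=\rho^{-\beta}$ and $\eta:=u^{\beta+2}\chi(u)$. As $u^\beta=v/w$, the functions
$$
w\eta=vu^2\chi(u)\qquad\text{and}\qquad v\eta=(v/w)\,w\eta
$$
are nonnegative and lie in $H^1_0(\Sigma)$. Lemma \ref{lem:super} with $f=v\eta$, and \eqref{eq:EL} with $f=w\eta$, give
\begin{align*}
\int\big(c\langle\nabla w,\nabla(v\eta)\rangle+Qvw\eta\big)&\geq\delta\int z^m\chi(u),\\
\int\big(c\langle\nabla v,\nabla(w\eta)\rangle+Qvw\eta\big)&=\int z^mu^2\chi(u).
\end{align*}
Both integrands on the left vanish almost everywhere on $\{v=0\}$. On $\{v>0\}$ their difference is
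$$
c\langle v\nabla w-w\nabla v,\nabla\eta\rangle=cv^2\langle\nabla u^{-\beta},\nabla\eta\rangle=-\frac2m\big((\beta+2)\chi(u)+u\chi'(u)\big)v^2|\nabla u|^2.
$$
Subtracting and dividing by $V$ completes the proof.
\end{proof}

\section{Total Curvature of Submanifolds}\label{sec:total}

We keep the notation of the last section. The next two propositions assume that $m\geq3$ and $v$ is extremal. They estimate the mean of the chord functions \eqref{eq:q} in opposite directions.

\begin{proposition}\label{prop:lower}
Let $u$ and $\delta=a^2-b^2$ be given by Lemma \ref{lem:center}. Then $\delta\geq1$, and if $\delta=1$ then $u=1$ almost everywhere with respect to $\mu$. In particular,
$$
\iint q_y(x)\,d\mu(x)\,d\mu(y)\geq1.
$$
\end{proposition}
\begin{proof}
Proposition \ref{prop:comparison} with $\chi=1$, followed by \eqref{eq:P} and the identity $\int u\,d\mu=\delta$, yields
$$
\frac{m+2}{m}\D(u)+\delta\leq\int u^2\,d\mu\leq\delta^2+\frac1m\D(u).
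$$
Since $\delta>0$, it follows that $\delta\geq1$. If $\delta=1$, then $\D(u)=0$ and $\int(u-1)^2\,d\mu=0$.
\end{proof}

For the upper bound we use a family of test functions which starts at a constant and concentrates at a point. The constant $\omega_m$ enters in the limit, because $\Sigma$ is Euclidean to first order at that point.

\begin{proposition}\label{prop:upper}
For every $y\in\Sigma$,
$$
\int q_y\,d\mu\leq(V/\omega_m)^{2/m}.
$$
\end{proposition}
\begin{proof}
We may assume that $z(y)>0$. Write $q:=q_y$ and $\ol q:=\int q\,d\mu>0$. Then $q=z\rho$, where $o=y$ and $a=b=z(y)$. For $s\geq0$ set
$$
B(s):=\int(1+sq)^{-m}\,d\mu,\qquad A(s):=\beta\int_0^1\tau^{\beta-1}B(\tau s)\,d\tau.
$$
These functions are positive and smooth on $[0,\infty)$, since $q$ is bounded.

We first show that $B\leq A^{1+1/\beta}$. Fix $s$, and let
$$
\phi:=(1+sq)^{-\beta},\qquad\chi(t):=s^2\int_0^1\tau^{\beta+1}(1+\tau st)^{-m}\,d\tau.
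$$
Then $(\beta+2)\chi(t)+t\chi'(t)=s^2(1+st)^{-m}$, while $|\nabla\phi|^2=\beta^2s^2(1+sq)^{-m}|\nabla q|^2$. So Proposition \ref{prop:comparison} gives
\be\label{eq:grad}
c\,\D(\phi)\leq\beta\int q^2\chi(q)\,d\mu=\beta\int\!\!\int_0^1\tau^{\beta-1}\frac{(\tau sq)^2}{(1+\tau sq)^m}\,d\tau\,d\mu.
\ee
On the other hand, integrating the derivative of $\tau\mapsto\tau^\beta(1+\tau sq)^{2-m}$ over $[0,1]$ shows that
\be\label{eq:phi2}
\phi^2=\beta\int_0^1\tau^{\beta-1}\frac{1-(\tau sq)^2}{(1+\tau sq)^m}\,d\tau.
\ee
By \eqref{eq:grad} and \eqref{eq:phi2}, the right side of \eqref{eq:S} is at most $A(s)$. The left side is $B(s)^{2/p}$, and $p/2=1+1/\beta$. This proves the claim.

Integration by parts gives $sA'=\beta(B-A)$. Hence $L:=A^{-1/\beta}$ satisfies
$$
sL'=L-\frac{B}{A^{1+1/\beta}}\geq L-1.
$$
So $(L-1)/s$ is nondecreasing. We have $A(0)=1$ and $A'(0)=-\beta m\ol q/(\beta+1)=-2\beta\ol q$. Thus $L(0)=1$ and $L'(0)=2\ol q$, which yields $L\geq1+2\ol qs$. Consequently
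\be\label{eq:B}
B(s)\leq L(s)^{-m/2}\leq(1+2\ol qs)^{-m/2}.
\ee

Finally take $\C^1$ coordinates $x$ on $\Sigma$, centered at $y$, in which the metric is Euclidean at $y$. Then $q=(1+o(1))z(y)^2|x|^2/2$. The substitution $\xi=z(y)\sqrt{s/2}\,x$ and Fatou's lemma give
$$
\liminf_{s\to\infty}s^{m/2}B(s)\geq\frac{2^{m/2}}{V}\int_{\R^m}\frac{d\xi}{(1+|\xi|^2)^m}=\frac{\omega_m}{2^{m/2}V}.
$$
Comparing this with \eqref{eq:B}, we obtain $\omega_m/V\leq\ol q^{\,-m/2}$.
\end{proof}

Theorem \ref{thm:sobolev} follows from the next result, applied to a relatively compact neighborhood of the support of $f$.

\begin{theorem}\label{thm:sobolev2}
Let $\Sigma$ be as in Section \ref{sec:comparison}, with $m\geq3$. Then $\E(f)\geq\omega_m^{2/m}\|f\|_p^2$ for all $f\in H^1_0(\Sigma)$.
\end{theorem}
\begin{proof}
Suppose not. By density, there is a relatively compact open set $O\subset\Sigma$ such that
$$
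\lambda:=\inf\big\{\E(f)\;\big|\;f\in H^1_0(O),\ \|f\|_p=1\big\}<\omega_m^{2/m}.
$$
We recall the standard argument, due to Aubin \cite{aubin}, which shows that $\lambda$ is attained. The sharp Sobolev inequality in $\R^m$ \cite{talenti} states that $c\|\nabla f\|_2^2\geq\omega_m^{2/m}\|f\|_p^2$. The metric of $\Sigma$ is continuous. So a partition of unity gives, for each $\e>0$, a constant $C_\e$ with
$$
\omega_m^{2/m}\|f\|_p^2\leq(1+\e)c\|\nabla f\|_2^2+C_\e\|f\|_2^2\qquad\text{on }H^1_0(O).
$$
In particular $\lambda>0$. A minimizing sequence has a subsequence which converges to some $f$ weakly in $H^1_0(O)$, strongly in $L^2$, and almost everywhere. Put $t:=\|f\|_p^p\in[0,1]$. The last inequality and the Brezis-Lieb lemma \cite{brezis-lieb} yield
$$
\lambda\geq\E(f)+\omega_m^{2/m}(1-t)^{2/p}\geq\lambda t^{2/p}+\omega_m^{2/m}(1-t)^{2/p}.
$$
This forces $t=1$. So $|f|$ is a minimizer.

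Let $v$ be the multiple of $|f|$ with $\E(v)=\int v^p=:V>0$. Then $\lambda=V^{2/m}$, and $v$ satisfies \eqref{eq:extremal} and \eqref{eq:EL} on $O$. It is bounded by Trudinger's argument \cite{trudinger} and Moser iteration, and continuous in $O$ by the De Giorgi-Nash theorem \cite[Ch. 8]{gilbarg-trudinger}. Thus $v$ is extremal on $O$. Propositions \ref{prop:lower} and \ref{prop:upper}, applied to $O$, give
\be\label{eq:chain}
1\leq\delta\leq\iint q_y(x)\,d\mu(x)\,d\mu(y)\leq(V/\omega_m)^{2/m}.
\ee
So $\lambda\geq\omega_m^{2/m}$, a contradiction.
\end{proof}

We can now prove the total curvature inequality, in the form needed for singular minimizers. The hypothesis $1\in H^1_0(\Sigma)$ holds when $\Sigma$ is closed. It implies that all bounded Lipschitz functions lie in $H^1_0(\Sigma)$.

\begin{corollary}\label{cor:total}
Let $\Sigma\neq\emptyset$ be as in Section \ref{sec:comparison}, with $m\geq2$, and suppose that $1\in H^1_0(\Sigma)$. Then \eqref{eq:total} holds. If $h$ is a positive constant and equality holds, then $\Sigma\subset\{d_o=r\}$ for some $o\in X$, where $r\in(0,\pi/2)$ is given by $\cot r=h$.
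\end{corollary}
\begin{proof}
For $m\geq3$, take $f=1$ in Theorem \ref{thm:sobolev2} and apply H\"older's inequality to obtain \eqref{eq:total}. For $m=2$, we have $\beta=0$, and Lemma \ref{lem:super} states that
\be\label{eq:T}
T(f):=\int\left(Qf-\frac{\langle\nabla\rho,\nabla f\rangle}{\rho}-\frac{\delta f}{\rho^2}\right)\geq\int\left(\frac{|\nabla^\perp\rho|}{\rho}-h\right)^2f
\ee
for $f\geq0$. Fix $y\in\Sigma$, and let $\psi:=1-\cos\dd_y$. Write $T_\e$ for $T$ when $\rho=\e+\psi$, so that $\delta=\e(2+\e)$. Rescaling at $y$ gives
\be\label{eq:4pi}
\liminf_{\e\to0}\int\frac{\delta}{\rho^2}\geq\int_{\R^2}\frac{2\,d\xi}{(1+|\xi|^2/2)^2}=4\pi.
\ee
Since $T_\e(1)\geq0$, it follows that $\int Q\geq4\pi=\omega_2$.

Now suppose that $h>0$ is constant and equality holds. Let $z:=\sqrt Q$, and $\mu$ be the normalized volume of $\Sigma$. Take $o$, $b$, $u$ and $\delta$ from Lemma \ref{lem:center}, where $a=\sqrt Q$. It suffices to show that $\delta=1$ and $u\equiv1$ on $\Sigma$. For then $b=h$, and $a(a-h\cos\dd_o)=1$. This means that $\cos\dd_o=h/\sqrt{1+h^2}=\cos r$ on $\Sigma$.

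If $m\geq3$, the constant $v:=z^\beta$ has $\E(v)=V=\omega_m$. So it is extremal by Theorem \ref{thm:sobolev2}. Equalities then hold in \eqref{eq:chain}, and Proposition \ref{prop:lower} gives the claim.

If $m=2$, then $T_\e(1)\to0$ by \eqref{eq:4pi}. So \eqref{eq:T} and Fatou's lemma show that $|\nabla^\perp\psi|=h\psi$ almost everywhere. Therefore $|\nabla\psi|^2=2\psi-Q\psi^2$. Since $0\leq\psi\leq2$, we also have $0\leq T_\e(\psi)\leq2T_\e(1)$. By dominated convergence,
$$
0=\lim_{\e\to0}T_\e(\psi)=\int\left(Q\psi-\frac{|\nabla\psi|^2}{\psi}\right)=2\int(Q\psi-1).
$$
Thus $\int q_y\,d\mu=1$ for every $y\in\Sigma$. So the constant $\delta$ from Lemma \ref{lem:center} is at most $1$. Next use \eqref{eq:T} with $\rho=u/z$ and $f=1$. Together with Jensen's inequality this gives
$$
1\geq\delta\int u^{-2}\,d\mu\geq\delta\left(\int u\,d\mu\right)^{-2}=\frac1\delta.
$$
Hence $\delta=1$. Equality then holds in Jensen's inequality, and so $u\equiv1$.
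\end{proof}

\begin{note}
Theorem \ref{thm:sobolev} allows $m=n$, in which case $h=0$. So a manifold with curvature at most $1$ and injectivity radius at least $\pi$ satisfies the critical Sobolev inequality of $\Sp^n$, with the same constants in both terms.
\end{note}

\section{The Isoperimetric Inequality}\label{sec:iso}

Here we deduce Theorem \ref{thm:main} from Corollary \ref{cor:total}. Let $m:=n-1$, and set
$$
\J(t):=\begin{cases}\I\big(\min\{t,\vol(M)-t\}\big),&\text{if $X=M$ is compact},\\ \I(t),&\text{otherwise}.\end{cases}
$$
If $t$ is the volume of a ball of radius $r\leq\pi/2$ in $\Sp^n$, then $\I(t)=\omega_m\sin^mr$ and $\I'(t)=m\cot r$. Recall that $\vol(M)\geq\omega_n$ when $X=M$. It follows that $\J$ is $\C^1$ wherever it is positive, and there
\be\label{eq:profile}
\J=\omega_m\big(1+(\J'/m)^2\big)^{-m/2}.
\ee
Let $\mathcal{S}$ be the space of measurable subsets of $X$ with finite volume, modulo null sets. It is complete with respect to the metric $\vol(E\triangle E')$. The \emph{isoperimetric deficit}
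$$
\F(E):=\per(E)-\J\big(\vol(E)\big)
$$
is lower semicontinuous on $\mathcal{S}$, and is bounded below by $-\omega_m$. We must show that $\F\geq0$.

For a set $E$ of finite perimeter, $\partial E$ will denote the support of its perimeter measure. We need the following regularity theorem. For $\R^n$ see \cite[Part III]{maggi}. In local coordinates on $M$, it is a case of the theory for energies $\int\langle A(x)\nu,\nu\rangle^{1/2}$ with H\"older coefficients \cite{simmons}.

\begin{lemma}[\cite{maggi,simmons}]\label{lem:regularity}
Let $E\subset M$ have finite perimeter. Suppose that each point of $M$ has a neighborhood $U$, and a constant $\Lambda$, such that
\be\label{eq:Lambda}
\per(E)\leq\per(E')+\Lambda\vol(E\triangle E')
\ee
whenever $E\triangle E'$ has compact closure in $U$. Then $\partial E$ is the disjoint union of a $\C^1$ hypersurface $\Sigma$, which is dense in $\partial E$, and a closed set $Z$ of Hausdorff dimension at most $n-8$, which is empty if $n\leq7$. Furthermore $\per(E)=\vol(\Sigma)$, and $\vol(\Sigma\cap B_r(x))\leq Cr^m$ for small $r$, locally uniformly in $x$.
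\end{lemma}

\begin{lemma}\label{lem:almost}
Let $\e\geq0$, and let $E\in\mathcal{S}$ have finite perimeter and satisfy $\J(\vol(E))>0$. Suppose that
\be\label{eq:ekeland}
\F(E)\leq\F(E')+\e\vol(E\triangle E')\qquad\text{for all }E'\in\mathcal{S}.
\ee
Then Lemma \ref{lem:regularity} applies to $E$. The hypersurface $\Sigma$ satisfies the hypotheses of Corollary \ref{cor:total}, with the constant
$$
h:=\frac{|\J'(\vol(E))|+\e}{m}.
$$
\end{lemma}
\begin{proof}
Fix $\Lambda>mh$. We claim that there is $\theta>0$ such that \eqref{eq:Lambda} holds for all $E'\subset M$ which lie within distance $\theta$ of $X$ and have $\vol(E\triangle E')<\theta$. For $E'\subset X$ this follows from \eqref{eq:ekeland}, since $\J$ is $\C^1$ near $\vol(E)$. Suppose then that $\partial X\neq\emptyset$. In a thin collar outside $X$, the distance from $X$ is smooth and has positive Laplacian. Applying the divergence theorem to its gradient on $E'\setminus X$ gives $\per(E'\cap X)\leq\per(E')$. Also $E\triangle(E'\cap X)\subset E\triangle E'$. So the claim follows from the case already treated, and Lemma \ref{lem:regularity} applies.

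The hypersurface $\Sigma$ lies in $X$ and has finite volume. It is nonempty, because $M$ is connected, and both $E$ and its complement have positive volume. Here we use that $\vol(M)=\infty$ if $X=M$ is not compact, by G\"unther's theorem.

Let $Y$ be as in \eqref{eq:first-var}. Extend it to a compactly supported $\C^1$ vector field on $M\setminus Z$, and let $E_t$ be the image of $E$ under its flow. Then
$$
\per(E_t)=\per(E)+t\int\dv_\Sigma Y+o(t),\qquad\vol(E\triangle E_t)=|t|\int|Y^\perp|+o(t).
$$
Use \eqref{eq:Lambda} for both signs of $t$, and then let $\Lambda$ decrease to $mh$. This yields \eqref{eq:first-var}.

It remains to check that $1\in H^1_0(\Sigma)$. Let $0\leq\eta_j\leq1$ be a $1$-Lipschitz function on $M$ with compact support, which equals $1$ on the ball of radius $j$ about a fixed point. Since $\vol(\Sigma)<\infty$, $\eta_j\to1$ in $H^1(\Sigma)$. If $Z\neq\emptyset$, then it has vanishing $(m-2)$-dimensional measure. So $Z\cap\textup{supp}(\eta_j)$ may be covered by finitely many small balls $B_{r_i}(x_i)$, with $\sum r_i^{m-2}$ as small as we wish. Let $\zeta_i$ be a $(1/r_i)$-Lipschitz function with values in $[0,1]$, which is $0$ on $B_{r_i}(x_i)$ and $1$ outside $B_{2r_i}(x_i)$. Set $\zeta:=\min_i\zeta_i$. Then $\eta_j\zeta$ has compact support in $\Sigma$. By the volume bound in Lemma \ref{lem:regularity},
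$$
\int\big((1-\zeta)^2+|\nabla\zeta|^2\big)\leq C_j\sum r_i^{m-2}.
$$
Thus $\eta_j\in H^1_0(\Sigma)$ for each $j$, which completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $\F(\Omega)<0$ for some $\Omega\in\mathcal{S}$. Choose $\e>0$ with $\omega_m\e<-\F(\Omega)$. By Ekeland's variational principle \cite{ekeland}, there is $E\in\mathcal{S}$ which satisfies \eqref{eq:ekeland} and $\F(E)\leq\F(\Omega)$. In particular $\per(E)<\J(\vol(E))$, so Lemma \ref{lem:almost} applies. The function $h\mapsto(1+h^2)^{-m/2}$ is $m$-Lipschitz. Hence Corollary \ref{cor:total} and \eqref{eq:profile} give
$$
\per(E)\geq\omega_m(1+h^2)^{-m/2}\geq\J\big(\vol(E)\big)-\omega_m\e.
$$
So $\F(E)\geq-\omega_m\e>\F(\Omega)$, a contradiction. Thus $\F\geq0$, which proves \eqref{eq:II}.

Now suppose that equality holds in \eqref{eq:II}, and $0<\vol(\Omega)<\omega_n/2$. Let $r<\pi/2$ be the radius of the ball in $\Sp^n$ with the same volume. Since $\Omega$ minimizes $\F$, Lemma \ref{lem:almost} applies with $\e=0$ and $h=\cot r$. Furthermore $\vol(\Sigma)=\omega_m\sin^mr$, so equality holds in Corollary \ref{cor:total}. Therefore $\partial\Omega\subset\{d_o=r\}$ for some $o\in X$.

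Let $D$ be the set of unit vectors $e\in T_oM$ with $\exp_o(re)\in\partial\Omega$. This set is closed and nonempty. We check that it is open. If $e\in D$, then $x:=\exp_o(re)$ is not in the cut locus of $o$. So the level set $\{d_o=r\}$ is smooth near $x$, and divides a small neighborhood of $x$ into two connected parts. The characteristic function of $\Omega$ is almost everywhere constant on each part. The two constants differ, since $x\in\partial\Omega$. Thus the level set lies in $\partial\Omega$ near $x$, and $D$ is open. It follows that $D$ is the whole unit sphere. So $\exp_o$ is a diffeomorphism from the closed ball of radius $r$ onto a geodesic ball $B\subset X$, and $\partial\Omega=\partial B$.

Write the metric of $B$ in polar coordinates as $dt^2+g_t$. By \eqref{eq:hess-d}, the volume element of $g_t$, divided by that of a sphere of radius $t$ in $\Sp^n$, is nondecreasing in $t$, and it tends to $1$ as $t\to0$. Since $\vol(\partial B)=\omega_m\sin^mr$, this ratio is identically $1$. Hence equality holds in \eqref{eq:hess-d}, which gives $g_t=\sin^2(t)\,g_{\Sp^m}$. So $B$ is isometric to a ball in $\Sp^n$, and $\vol(B)=\vol(\Omega)$.

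Finally, $M\setminus B$ is connected because $\partial B$ is. So $\Omega$ is either $B$ or $M\setminus B$, up to a null set. In the second case $X=M$ and $\vol(M)=2\vol(\Omega)<\omega_n$, which is impossible. Thus $\Omega=B$.
\end{proof}

\begin{note}
A curvature bound alone does not imply \eqref{eq:II}. In the flat product of $\R^{n-1}$ with a circle, consider the product of a ball with the circle. If its volume is fixed and the circle shrinks, then its perimeter tends to $0$.
\end{note}

\begin{note}
In dimensions $2$ and $4$, Kloeckner and Kuperberg \cite{kloeckner-kuperberg} assume only that geodesics within $\Omega$ are unique, and they use a weaker curvature condition. Theorem \ref{thm:main} places no condition on the shape of $\Omega$. On the other hand, its proof uses chords which leave $\Omega$, and so it needs the ambient domain $X$. Whether their hypotheses imply \eqref{eq:II} in other dimensions is not decided here.
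\end{note}

\end{document}
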